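\documentclass{article}
\usepackage[a4paper,textwidth=15cm,textheight=21.5cm,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
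\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\title{Ricci flows with half positive isotropic curvature\\ have no bubble-sheet singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Ricci flow on a closed oriented four-manifold with half positive isotropic curvature cannot have $\sph^2\times\R^2$, or a quotient of it, as a tangent flow at its first singular time. For positive isotropic curvature this follows from Hamilton's pinching estimates, but under the one-sided condition the corresponding statement for Hamilton's ODE is false. As an application, if a Ricci flow starts near the Fubini--Study metric, with no symmetry assumed, then each of its nonflat tangent flows is the Feldman--Ilmanen--Knopf shrinker or a smooth shrinker with half positive isotropic curvature.
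\end{abstract}

\section{Introduction}

A solution of Hamilton's Ricci flow \cite{Ham82}
$$
\partial_t g(t)=-2\Ric_{g(t)}
$$
on a closed manifold of positive scalar curvature becomes singular in finite time. In dimension four, Bamler \cite{Bam20} showed that the tangent flows at the singular time are gradient shrinking Ricci solitons, or shrinkers, with at most isolated orbifold singularities. One of these, the bubble-sheet $\sph^2\times\R^2$, is a principal obstacle to a theory of surgery, since it describes the collapse of a two-parameter family of spheres and contains no neck along which to cut. It is therefore important to know which curvature conditions rule it out.

\begin{definition}
\label{def:half-PIC}
An oriented Riemannian four-manifold has \emph{half positive isotropic curvature} (is half-PIC) if
\begin{equation}
\label{eqn:half-PIC}
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}>0
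\end{equation}
for every positively oriented orthonormal frame. It is \emph{half-NIC} if the weak inequality holds for every such frame.
\end{definition}

Requiring \eqref{eqn:half-PIC} for frames of both orientations gives the PIC condition of Micallef--Moore \cite{MM88}. For PIC flows, Hamilton \cite{Ham97} proved pinching estimates which exclude the bubble-sheet. These estimates underlie the classification of closed PIC four-manifolds by Hamilton, Chen--Zhu and Chen--Tang--Zhu \cite{Ham97,CZ06,CTZ12}. Their higher-dimensional counterparts are due to Brendle \cite{Bre19} and Brendle--Tsiamis \cite{BT26}.

The half-PIC condition is also preserved by the flow \cite{Ham97}, and it admits many more examples. Every anti-self-dual metric of positive scalar curvature is half-PIC, and so is every small perturbation of the Fubini--Study metric once the orientation is reversed. Much less is known about the singularities of these flows. Richard--Seshadri \cite{RS16} classified the half-PIC Einstein manifolds, and Cao--Xie \cite{CX23,CX25} obtained curvature estimates and partial classifications for half-PIC and half-NIC shrinkers. However, a tangent flow is a priori only half-NIC, and the bubble-sheet is half-NIC. Thus no classification of shrinkers can decide whether it occurs. Our main result decides this question.

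\begin{theorem}
\label{thm:main}
Let $(M^4,g(t))_{t\in[-T,0)}$ be a Ricci flow on a closed connected oriented manifold which becomes singular at time $0$.
\begin{enumerate}[(i)]
\item If $g(-T)$ is half-PIC, then no tangent flow at time $0$ is $\sph^2\times\R^2$ or a quotient of it.
\item If $g(-T)$ is half-NIC and such a tangent flow occurs, then $g(t)$ is locally K\"ahler for all $t\in(-T,0)$.
\end{enumerate}
\end{theorem}

The product flow on $\sph^2\times T^2$ shows that the situation in (ii) does arise. No Type~I bound is assumed. Moreover, Hamilton's ODE has half-PIC solutions which converge after scaling to the curvature tensor of $\sph^2\times\R^2$ (Remark~\ref{rem:ODE}), so the theorem does not follow from an ODE-invariant pinching set.

To state the consequences, recall that there are two noncompact irreducible K\"ahler shrinkers in complex dimension two \cite{CDS24,BCCD24,LW23}. They are the FIK shrinker on the blow-up of $\C^2$ \cite{FIK03} and the BCCD shrinker on the blow-up of $\CP^1\times\C$ \cite{BCCD24}. We write $\Theta(g)=\exp(\inf_{\tau>0}\mu(g,\tau))$, where $\mu$ is Perelman's entropy \cite{Per02}.

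\begin{theorem}
\label{thm:models}
Let $(M^4,g(t))_{t\in[-T,0)}$ be as in Theorem~\ref{thm:main}(i), and let $N$ be a nonflat tangent flow at time $0$.
\begin{enumerate}[(i)]
\item If $N$ splits off a line, then it is a round neck $(\sph^3/G)\times\R$.
\item If $N$ is smooth, then it is half-PIC, or it is finitely covered by the FIK or the BCCD shrinker. If $M$ is spin, only the first alternative is possible.
\item If $\Theta(g(-T))>0.57$, then $N$ is smooth, and it is half-PIC or is the FIK shrinker.
\end{enumerate}
\end{theorem}

Part (iii) applies to all initial metrics near the Fubini--Study metric (Corollary~\ref{cor:FS}). This metric is dynamically unstable \cite{Kro20}, and numerical work of Garfinkle--Isenberg--Knopf--Wu \cite{GIKW24} indicates that unstable symmetric perturbations develop FIK singularities. We do not classify the half-PIC shrinkers, so Theorem~\ref{thm:models} is not a complete list of singularity models. We also leave open whether the BCCD shrinker occurs in (ii).

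The proof of Theorem~\ref{thm:main} starts from Hamilton's observation that the least half-isotropic curvature is a supersolution of a linear heat equation. On the bubble-sheet, the potential in this equation is exactly $1/|t|$, which is the critical size for a scale-invariant lower bound. We show that, after averaging against the conjugate heat kernel, the first-order deviation of the potential from $1/|t|$ is a time derivative. The remaining errors are integrable by the convergence rate of Fang--Li \cite{FL25}, which is our main external input. For related results on cylindrical singularities, see Colding--Minicozzi \cite{CM25} and Bamler--Lai \cite{BL26}.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:preliminaries} recalls the facts we need about tangent flows and the half-PIC condition. The averaged potential is estimated in Section~\ref{sec:potential}. Theorems~\ref{thm:main} and~\ref{thm:models} are proved in Section~\ref{sec:models}.

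\section{Preliminaries}
\label{sec:preliminaries}

Throughout, $(M^4,g(t))_{t\in[-T,0)}$ is a Ricci flow on a closed connected oriented manifold which becomes singular at time $0$. We set
$$
\tau=-t,\qquad s=-\log\tau,\qquad \Box=\partial_t-\Delta,
$$
and we use $t$, $\tau$ and $s$ interchangeably to label a time.

A \emph{conjugate heat kernel based at the singular time} is a limit $\nu=(\nu_t)$, smooth on compact subsets of $M\times[-T,0)$, of conjugate heat kernels based at points $(p_i,t_i)$ with $t_i\nearrow0$. Each $d\nu_t=(4\pi\tau)^{-2}e^{-f}dV_{g(t)}$ is a probability measure, and
\begin{equation}
\label{eqn:duality}
\frac{d}{dt}\int_M u\,d\nu_t=\int_M\Box u\,d\nu_t
\end{equation}
for every $u\in C^{2,1}$. The tangent flows at time $0$ are the limits, in the sense of \cite{Bam20}, of parabolic rescalings of $(M,g(t),\nu_t)$ for such $\nu$. The convergence is smooth on the regular part of the limit.

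We use two general estimates. The Gaussian concentration inequality of Hein--Naber \cite{HN14} passes to the limit and gives
\begin{equation}
\label{eqn:concentration}
\nu_t(X)\,\nu_t(Y)\leq\exp\Big(-\frac{d_{g(t)}(X,Y)^2}{8\tau}\Big)
\end{equation}
for measurable $X,Y\subset M$. Also, $\Box R=2|\Ric|^2\geq R^2/2$, so by \eqref{eqn:duality} the function $m(t)=\int R\,d\nu_t$ satisfies $m'\geq m^2/2$. As $m$ is finite for all $t<0$, it follows that
\begin{equation}
\label{eqn:average-R}
\int_M\tau R\,d\nu_t\leq2 .
\end{equation}

Let $x=(x_1,x_2)$ be the coordinate and $g_E$ the metric on $\R^2$, and let
$$
\bar g(t)=2|t|\,g_{\sph^2}+g_E,\qquad \bar g=\bar g(-1),\qquad \Om_r=\sph^2\times\{|x|\leq r\}.
$$
A \emph{bubble-sheet} is a quotient $(\sph^2\times\R^2)/\Gamma$, where $\Gamma\subset O(3)\times O(2)$ is finite and acts freely. These are all the smooth shrinkers covered by $\sph^2\times\R^2$. Its potential is $\bar f=|x|^2/4+\mathrm{const}$, normalized so that $(4\pi)^{-2}e^{-\bar f}dV_{\bar g}$ has mass one on the quotient. We always lift tensors and maps defined on the quotient to $\sph^2\times\R^2$. Let $\gamma$ be the probability measure on $\sph^2\times\R^2$ proportional to $e^{-|x|^2/4}dV_{\bar g}$, so that
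\begin{equation}
\label{eqn:tail}
\gamma\big(\{|x|^2/4\geq L\}\big)=e^{-L}\qquad\text{for }L\geq0.
\end{equation}

Given $\nu$, let $\phi_t$ be the diffeomorphisms generated by $-\nabla f$. The \emph{modified flow} $g_s=\tau^{-1}\phi_t^*g(t)$, $f_s=\phi_t^*f(t)$ satisfies
\begin{equation}
\label{eqn:modified}
\partial_sg_s=\cE(g_s,f_s):=g_s-2\Ric_{g_s}-2\nabla^2f_s,\qquad \partial_sf_s=\tfrac12\tr_{g_s}\partial_sg_s .
\end{equation}
We need the strong uniqueness theorem of Fang--Li for cylindrical tangent flows and their quotients, in the following form.

\begin{theorem}[\cite{FL25}]
\label{thm:FL}
Suppose that a tangent flow at $\nu$ is the bubble-sheet $(\sph^2\times\R^2)/\Gamma$. For every small $\eps>0$ there are constants $C,s_0$ and an embedding $\psi:(\sph^2\times\R^2)/\Gamma\to M$, independent of $s$, such that
\begin{equation}
\label{eqn:FL}
\sum_{j=0}^4\Big(|\bar\nabla^j(\psi^*g_s-\bar g)|+|\bar\nabla^j(\psi^*f_s-\bar f)|\Big)\leq C\,e^{|x|^2/8}s^{-1+\eps}
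\end{equation}
whenever $s\geq s_0$ and $|x|^2/4\leq(1-\eps)\log s$.
\end{theorem}

In \cite{FL25}, $\psi$ is given as a compatible sequence of embeddings of an exhaustion. We write $\Psi_s=\phi_t\circ\psi$. By \eqref{eqn:modified}, the measure $e^{-f_s}dV_{g_s}$ does not depend on $s$. Letting $s\to\infty$ in \eqref{eqn:FL} shows that its pullback by $\psi$ is $e^{-\bar f}dV_{\bar g}$. Since the total masses agree,
\begin{equation}
\label{eqn:pushforward}
(\Psi_s)_*\gamma=\nu_t .
\end{equation}

We now turn to the curvature. Our sign convention is that $R_{1212}$ is a sectional curvature. With respect to $\Lambda^2=\Lambda^+\oplus\Lambda^-$, the curvature operator has diagonal blocks $A$, $A^-$ and off-diagonal block $B$. As in \cite{Ham86,Ham97}, we normalize them so that
$$
A(\omega,\omega)=R_{1212}+R_{3434}+2R_{1234}\qquad\text{for }\omega=\tfrac1{\sqrt2}(e_1\wedge e_2+e_3\wedge e_4)
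$$
and any positively oriented orthonormal frame. Then $\tr A=R/2$, and in an evolving orthonormal frame
\begin{equation}
\label{eqn:evolution-A}
\Box A=A^2+2A^\#+BB^T,
\end{equation}
where $A^\#$ is the adjugate of $A$. Let $A_1\leq A_2\leq A_3$ be the eigenvalues of $A$, and set
$$
a:=A_1+A_2 .
$$
The left side of \eqref{eqn:half-PIC} equals $\tr A-A(\omega,\omega)$. Hence half-PIC means $a>0$ and half-NIC means $a\geq0$. In the half-NIC case,
\begin{equation}
\label{eqn:algebra}
A_3\geq0,\qquad 0\leq a\leq R/3 .
\end{equation}
For $\bar g(t)$, with either orientation, $A_1=A_2=0$ and $2\tau A_3=1$.

Fix a point in spacetime, and extend a unit eigenvector for $A_3$ to a unit section $\omega$ with $\nabla\omega=\Delta\omega=\partial_t\omega=0$ at that point. The smooth function $\tr A-A(\omega,\omega)$ touches $a$ from above there. Thus \eqref{eqn:evolution-A} gives Hamilton's inequality
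\begin{equation}
\label{eqn:evolution-a}
\Box a\geq2A_3\,a+A_1^2+A_2^2
\end{equation}
in the barrier sense. In particular, both conditions in Definition~\ref{def:half-PIC} are preserved. We use \eqref{eqn:evolution-a} through the average of $\log a$, in the manner of Nash and Moser.

\begin{lemma}
\label{lem:log-average}
Suppose that $g(t_0)$ is half-PIC. Then for all $t\in[t_0,0)$,
$$
\int_M\log a\,d\nu_t\geq\log\min_M a(\cdot,t_0)+\int_{t_0}^t\int_M2A_3\,d\nu_{t'}\,dt' .
$$
\end{lemma}

\begin{proof}
The function $A_3$ is locally Lipschitz in spacetime. Hence there is a classical solution of $\Box w=2A_3$ with constant initial value $w(\cdot,t_0)=\log\min_Ma(\cdot,t_0)$. Since $\Box e^w=(2A_3-|\nabla w|^2)e^w\leq2A_3e^w$, the maximum principle and \eqref{eqn:evolution-a} give $e^w\leq a$. The lemma follows by applying \eqref{eqn:duality} to $w$.
\end{proof}

The borderline case of \eqref{eqn:evolution-a} is described by the next lemma; compare \cite{RS16,CX25}.

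\begin{lemma}
\label{lem:strong-max}
Let $(N^4,g(t))_{t\in I}$ be a connected oriented half-NIC Ricci flow with $R>0$, where $I$ is an open interval. If $a$ vanishes at some point at time $t_1\in I$, then for all $t\in I$ with $t<t_1$ the metric $g(t)$ is locally K\"ahler, with self-dual K\"ahler form.
\end{lemma}

\begin{proof}
By \eqref{eqn:algebra} and \eqref{eqn:evolution-a} we have $\Box a\geq0$. The strong maximum principle gives $a\equiv0$ for $t<t_1$, and then \eqref{eqn:evolution-a} gives $A_1=A_2=0$. So locally $A=\frac R2\,\omega\otimes\omega$ for a smooth unit section $\omega$ of $\Lambda^+$. Evaluating \eqref{eqn:evolution-A} on $(\theta,\theta)$, for $\theta\in\Lambda^+$ orthogonal to $\omega$, yields
$$
-R\,|\langle\nabla\omega,\theta\rangle|^2=|B^T\theta|^2 .
$$
Therefore $\nabla\omega=0$.
\end{proof}

\begin{remark}
\label{rem:ODE}
Hamilton's ODE preserves the family
$$
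A=\operatorname{diag}(\alpha,\alpha,\beta-2\alpha),\qquad B=\operatorname{diag}(0,0,b),\qquad A^-=\operatorname{diag}(0,0,\beta),
$$
on which it reads $\alpha'=\alpha(2\beta-3\alpha)$, $\beta'=\beta^2+b^2$, $b'=2b(\beta-\alpha)$. Put $X=\alpha/b$ and $Y=\beta/b$, and use $\int b\,dt$ as the time variable. Then
$$
\dot X=-X^2,\qquad \dot Y=1-Y^2+2XY .
$$
A solution starting near $(0,1)$ with $X>0$ is half-PIC and converges to $(0,1)$, which represents $\sph^2\times\R^2$. Along it, the component $R_{1234}$ is comparable to $a$. For an actual metric near $\bar g$, this component has zero average over each two-sphere to first order. This is the additional information that enters Lemma~\ref{lem:linearization} below.
\end{remark}

\section{The potential near a bubble-sheet singularity}
\label{sec:potential}

In this section we bound the average of $2\tau A_3-1$ from below at a bubble-sheet singularity. We first show that, in the region covered by Theorem~\ref{thm:FL}, this function is in the range of the drift heat operator up to quadratic errors. Let
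$$
\cL=\Delta_{\R^2}-\tfrac12\,x\cdot\nabla,
$$
which is symmetric with respect to $\gamma$. We denote by $\langle\,\cdot\,\rangle$ the average of a function or tensor on $\sph^2\times\R^2$ under the action of $SO(3)$.

\begin{lemma}
\label{lem:linearization}
In the setting of Theorem~\ref{thm:FL}, let $\delta=e^{|x|^2/8}s^{-1+\eps}$. For large $s$ there is a smooth function $u(x,s)$ on $\{|x|^2/4\leq(1-\eps)\log s\}$ such that $|u|\leq C\delta$ and
\begin{equation}
\label{eqn:linearization}
\Big|\big\langle(2\tau A_3-1)\circ\Psi_s\big\rangle+(\partial_s-\cL)u\Big|\leq C(1+|x|)\,\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
Set $h=\psi^*g_s-\bar g$ and $\chi=\psi^*f_s-\bar f$. In the given region $\delta\leq s^{-(1-\eps)/2}$, so $h$ and $\chi$ are small in $C^4$. Since $\cE(\bar g,\bar f)=0$, Taylor's theorem and \eqref{eqn:modified} give
\begin{equation}
\label{eqn:taylor-flow}
\partial_sh=\cE'(h,\chi)+E,\qquad |E|+|\bar\nabla E|+|\bar\nabla^2E|\leq C(1+|x|)\,\delta^2 ,
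\end{equation}
where $\cE'$ is the linearization of $\cE$ at $(\bar g,\bar f)$. The factor $1+|x|$ comes from $\bar\nabla\bar f$. At $\bar g$ the eigenvalue $A_3$ is simple, so near $\bar g$ it depends smoothly on the $2$-jet of the metric. Hence
\begin{equation}
\label{eqn:taylor-A3}
(2\tau A_3-1)\circ\Psi_s=\ell(h)+O(\delta^2),
\end{equation}
where $\ell$ is the linearization of $2A_3$ at $\bar g$.

The group $SO(3)$ preserves $\bar g$, $\bar f$ and the orientation. Therefore $\cE'$ and $\ell$ commute with averaging. There is no nonzero invariant one-form on $\sph^2$, so
$$
\langle h\rangle=2\varphi\,g_{\sph^2}+k
$$
for a function $\varphi$ and a symmetric two-tensor $k$ on a domain in $\R^2$. It thus suffices to compute $\cE'$ and $\ell$ within the class of warped products $g_B+\varrho^2g_{\sph^2}$, with $f$ a function on the base. For these, the two components of $\cE$ are
\begin{align}
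\cE|_{\sph^2}&=\big(\varrho^2-2+\Delta_B\varrho^2-g_B(\nabla f,\nabla\varrho^2)\big)\,g_{\sph^2},\label{eqn:fibre}\\
\cE|_{B}&=g_B-R_B\,g_B+4\varrho^{-1}\nabla^2\varrho-L_{\nabla f}\,g_B,\label{eqn:base}
\end{align}
where $R_B$ is the scalar curvature of $g_B$ and $L$ denotes the Lie derivative. If $e_1,e_2$ are tangent to the sphere, then $R_{1234}=0$. Moreover, $e_1\wedge e_2+e_3\wedge e_4$ is an eigenvector of $A$, because it spans the subspace of $\Lambda^+$ fixed by the isotropy group. So, near $\bar g$,
\begin{equation}
\label{eqn:A3-warped}
2A_3=2\varrho^{-2}\big(1-|\nabla\varrho|^2\big)+R_B .
\end{equation}

We linearize these formulas by substituting $\varrho^2=2(1+\varphi)$, $g_B=g_E+k$ and $f=\bar f+\langle\chi\rangle$. Let
$$
S(k)=\partial_i\partial_jk_{ij}-\Delta\tr k
$$
be the linearized scalar curvature operator of $\R^2$, and put $q=S(k)$. From \eqref{eqn:A3-warped},
\begin{equation}
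\label{eqn:ell}
\ell(\langle h\rangle)=-\varphi+q .
\end{equation}
From \eqref{eqn:taylor-flow} and \eqref{eqn:fibre},
\begin{equation}
\label{eqn:phi}
(\partial_s-\cL)\varphi=\varphi+O\big((1+|x|)\delta^2\big).
\end{equation}
From \eqref{eqn:taylor-flow} and \eqref{eqn:base}, with $Z=\nabla\langle\chi\rangle-k(x/2)$ denoting the variation of $\nabla f$,
$$
\partial_sk=k-q\,g_E+2\nabla^2\varphi-L_Z\,g_E-L_{x/2}\,k+\langle E\rangle|_B .
$$
We apply $S$ to this equation. The operator $S$ annihilates Lie derivatives of $g_E$, and in particular Hessians. We also have $S(q\,g_E)=-\Delta q$. Finally, $L_{x/2}k=\frac12x\cdot\nabla k+k$, and so $S(L_{x/2}k)=\frac12x\cdot\nabla q+2q$. Consequently,
\begin{equation}
\label{eqn:q}
(\partial_s-\cL)q=-q+O\big((1+|x|)\delta^2\big).
\end{equation}
Let $u=\varphi+q$. Then $|u|\leq C\delta$ by \eqref{eqn:FL}, and \eqref{eqn:linearization} follows from \eqref{eqn:taylor-A3}, \eqref{eqn:ell}, \eqref{eqn:phi} and \eqref{eqn:q}.
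\end{proof}

The complement of the region in Lemma~\ref{lem:linearization} has measure $s^{-1+\eps}$, which is not integrable in $s$. We therefore need control of $A_3$ on a larger set, although a much weaker rate will do. We obtain it by flowing forward from an earlier time, as in the extension step of Colding--Minicozzi \cite{CM25}. For a Ricci flow $g(t)$ on a subset of $\sph^2\times\R^2$, define
$$
\cD=|g-\bar g|+|\nabla-\bar\nabla|+|\Rm-\overline{\Rm}|+|\nabla\Rm|+|\nabla^2\Rm| .
$$
Here the barred quantities refer to $\bar g(t)$. The first three norms are taken with respect to $\bar g(t)$, and the last two with respect to $g(t)$. We fix $\sigma=2^{-10}$.

\begin{lemma}
\label{lem:persistence}
There are $c\in(0,1)$ and $r_0<\infty$, depending only on $\Gamma$, with the following property. Let $(M,g(t))_{t\in[-1,0)}$ be a closed Ricci flow, let $r\geq r_0$, and let $\Psi:\Om_{2r}/\Gamma\to M$ be an embedding. If the flow $\Psi^*g(t)$ satisfies $\cD\leq e^{-r^2}$ on $\Om_{2r}\times\{-1\}$, then it satisfies $\cD\leq e^{-cr^2}$ on $\Om_r\times[-1,-\sigma]$.
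\end{lemma}

\begin{proof}
All constants in this proof depend only on $\Gamma$. We first treat a short time step.

\begin{claim}
\label{claim:step}
There are $\beta_0,\vartheta\in(0,1)$ and $C,d_0<\infty$ such that the following holds. Let $t_1\in[-1,-\sigma)$, $t_2=\min\{t_1+\vartheta,-\sigma\}$, $d\geq d_0$ and $\rho>2d$. If $\cD\leq\beta\leq\beta_0$ on $\Om_\rho\times\{t_1\}$, then
$$
\cD\leq C\big(\beta+e^{-d^2/C}\big)\qquad\text{on }\Om_{\rho-2d}\times[t_1,t_2].
$$
\end{claim}

\begin{proof}
If $\beta_0$ is small, then at time $t_1$ the balls of a definite radius about the points of $\Psi(\Om_{\rho-1})$ have bounded curvature and volume bounded below. By pseudolocality (\cite[Theorem~10.3]{Per02}, \cite{Lu10}), we can choose $\vartheta$ so that $|\Rm|\leq C$ on $\Om_{\rho-1}\times[t_1,t_2]$. Shi's local estimates with initial derivative bounds \cite[Theorem~3.29]{MT07} then bound
$$
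P:=|\nabla\Rm|^2+|\nabla^2\Rm|^2
$$
on $\Om_{\rho-2}\times[t_1,t_2]$. On this set $g(t)$ is uniformly equivalent to $\bar g$. The connection $\bar\nabla$ does not depend on time, and $|\partial_t\nabla|\leq C|\nabla\Rm|$, so $\nabla-\bar\nabla$ is bounded there as well. Together with the evolution equations of $\nabla\Rm$ and $\nabla^2\Rm$, this gives a constant $C_1$ with
$$
P\leq C_1,\qquad \Box P\leq C_1P,\qquad |\nabla x_i|^2+|\Delta x_i|\leq C_1 .
$$

Fix $y\in\R^2$ with $|y|\leq\rho-2d$. If $d\geq4$, the set $Q=\{|x_i-y_i|\leq d\text{ for }i=1,2\}$ is contained in $\Om_{\rho-2}$. Let $\lambda=d/(4C_1)$, which is at least $1$ if $d_0$ is large, and define
$$
b=\beta^2e^{C_1(t-t_1)}+2C_1\,e^{2C_1\lambda^2(t-t_1)-\lambda d}\sum_{i=1}^2\cosh\big(\lambda(x_i-y_i)\big).
$$
Then $\Box b\geq C_1b$ on $Q\times[t_1,t_2]$, and $b\geq P$ on the parabolic boundary. Hence $P\leq b$. At $x=y$ this says that
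$$
P\leq e^{C_1}\beta^2+4C_1e^{-d^2/(8C_1)} .
$$
This bounds the last two terms of $\cD$, and integration in time bounds $\nabla-\bar\nabla$.

At a fixed point, the pair $(g,\Rm)$ solves a smooth ODE with forcing term $(0,\Delta\Rm)$. The pair $(\bar g,\overline{\Rm})$ solves the same ODE without forcing, and both stay in a fixed compact subset of its domain. Since $|\Delta\Rm|\leq C\sqrt P$, Gronwall's inequality bounds the remaining two terms.
\end{proof}

We apply Claim~\ref{claim:step} at most $J=\lceil1/\vartheta\rceil$ times, starting with $t_1=-1$ and $\rho=2r$, and taking $d=r/(2J)$. For large $r$ the hypothesis $\beta\leq\beta_0$ holds at each step. The result is $\cD\leq Ce^{-r^2/C}$ on $\Om_r\times[-1,-\sigma]$, which proves the lemma.
\end{proof}

The exponent $c$ does not depend on the parameter $\eps$ of Theorem~\ref{thm:FL}. From now on we fix $\eps$ so small that
\begin{equation}
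\label{eqn:eps}
\eps\leq c/16 .
\end{equation}

\begin{lemma}
\label{lem:large-set}
Suppose that a tangent flow at $\nu$ is a bubble-sheet. For all large $s$ there is a set $U_s\subset M$ such that
$$
|2\tau A_3-1|\leq Cs^{-c/4}\quad\text{on }U_s\times\{t\},\qquad \nu_t(M\setminus U_s)\leq2s^{-2}.
$$
\end{lemma}

\begin{proof}
Let $\tau'=\tau/\sigma$ and $s'=s+\log\sigma$. Consider the rescaled flow $\tilde g(t')=\tau'^{-1}g(\tau't')$ with the measures $\tilde\nu_{t'}=\nu_{\tau't'}$. Its times $-1$ and $-\sigma$ correspond to $s'$ and $s$. Put $r^2=\frac14\log s$. By \eqref{eqn:FL}, the flow $\Psi_{s'}^*\tilde g$ satisfies
$$
\cD\leq Ce^{r^2/2}s^{-1+\eps}=Cs^{-7/8+\eps}\leq e^{-r^2}\qquad\text{on }\Om_{2r}\times\{-1\}
$$
when $s$ is large. Lemma~\ref{lem:persistence} gives $\cD\leq s^{-c/4}$ on $\Om_r\times[-1,-\sigma]$. So the first assertion holds for $U_s=\Psi_{s'}(\Om_r)$.

Let $X=\Psi_{s'}(\Om_{r/2})$. Choose a cutoff function $\zeta$ of $|x|/r$, with values in $[0,1]$, which equals $1$ on $\Om_{r/4}$ and is supported in $\Om_{r/2}$. We regard it as a time-independent function on $M$. Then $|\Delta_{\tilde g}\zeta|\leq C/r$ on $M\times[-1,-\sigma]$. By \eqref{eqn:duality}, \eqref{eqn:pushforward} and \eqref{eqn:tail},
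$$
\tilde\nu_{-\sigma}(X)\geq\int_M\zeta\,d\tilde\nu_{-1}-\frac Cr\geq1-e^{-r^2/64}-\frac Cr\geq\frac12 .
$$
Every curve from $X$ to $M\setminus U_s$ crosses the image of $\Om_r\setminus\Om_{r/2}$, and so has $\tilde g(-\sigma)$-length at least $r/4$. The concentration inequality \eqref{eqn:concentration} now gives
$$
\nu_t(M\setminus U_s)\leq2\exp\Big(-\frac{r^2}{128\,\sigma}\Big)=2s^{-2}.
$$
This is the second assertion.
\end{proof}

We can now prove the main estimate of this section.

\begin{proposition}
\label{prop:potential}
Suppose that $A_3\geq0$ on $M\times[-T,0)$ and that a tangent flow at $\nu$ is a bubble-sheet. Then there is $C<\infty$ such that
\begin{equation}
\label{eqn:potential}
\int_{-T}^t\Big(\int_M2A_3\,d\nu_{t'}-\frac1{|t'|}\Big)dt'\geq-C\qquad\text{for all }t\in[-T,0).
\end{equation}
\end{proposition}

\begin{proof}
Let $V=(2\tau A_3-1)\circ\Psi_s$. In view of \eqref{eqn:pushforward} and $dt=\tau\,ds$, it is enough to bound $\int_{s_1}^{s_2}\int V\,d\gamma\,ds$ from below, for one large $s_1$ and all $s_2\geq s_1$.

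Let $\eta_0:\R\to[0,1]$ be smooth, with $\eta_0=1$ on $(-\infty,0]$ and $\eta_0=0$ on $[1,\infty)$. Set
$$
L(s)=(1-2\eps)\log s,\qquad \eta(x,s)=\eta_0\big(|x|^2/4-L(s)\big).
$$
For large $s$, Lemma~\ref{lem:linearization} applies on the support of $\eta$. The function $I(s)=\int\eta u\,d\gamma$ satisfies $|I(s)|\leq Cs^{-1+\eps}$. Both $\eta$ and $\gamma$ are $SO(3)$-invariant, so \eqref{eqn:linearization} and an integration by parts give
$$
\int\eta V\,d\gamma=-I'(s)+\int u\,(\partial_s+\cL)\eta\,d\gamma+O\Big(\int\eta\,(1+|x|)\,\delta^2\,d\gamma\Big).
$$
The last term is $O\big(s^{-2+2\eps}(\log s)^{3/2}\big)$. The function $(\partial_s+\cL)\eta$ is $O(\log s)$ and is supported in $\{L\leq|x|^2/4\leq L+1\}$. By \eqref{eqn:tail}, the middle term is therefore bounded in absolute value by
$$
C\log s\cdot e^{L/2}s^{-1+\eps}\cdot e^{-L}=Cs^{-3/2+2\eps}\log s .
$$
Since $\eps\leq1/16$, we conclude that
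\begin{equation}
\label{eqn:inner}
\int\eta V\,d\gamma\geq-I'(s)-Cs^{-5/4}.
\end{equation}

For the remaining part we use Lemma~\ref{lem:large-set}. On $\Psi_s^{-1}(U_s)$ we have $V\geq-Cs^{-c/4}$. The complement of this set has $\gamma$-measure at most $2s^{-2}$, and there $V\geq-1$ because $A_3\geq0$. The support of $1-\eta$ has $\gamma$-measure at most $e^{-L}=s^{-1+2\eps}$. By \eqref{eqn:eps},
\begin{equation}
\label{eqn:outer}
\int(1-\eta)V\,d\gamma\geq-Cs^{-1-c/4+2\eps}-2s^{-2}\geq-Cs^{-1-c/8}.
\end{equation}
The function $I$ is bounded, and the error terms in \eqref{eqn:inner} and \eqref{eqn:outer} are integrable on $[s_1,\infty)$. Adding the two inequalities and integrating in $s$ proves the proposition.
\end{proof}

\section{Singularities of half-PIC flows}
\label{sec:models}

We first combine Lemma~\ref{lem:log-average} with Proposition~\ref{prop:potential} to exclude bubble-sheets.

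\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $g(-T)$ is half-NIC and that a tangent flow at some $\nu$ is a bubble-sheet. Then \eqref{eqn:algebra} holds at all times.

\begin{claim}
\label{claim:never-PIC}
There is no $t_0\in[-T,0)$ for which $g(t_0)$ is half-PIC.
\end{claim}

\begin{proof}
Suppose that $g(t_0)$ is half-PIC. Since $\log\tau=\log|t_0|-\int_{t_0}^t|t'|^{-1}dt'$, Lemma~\ref{lem:log-average} and Proposition~\ref{prop:potential} give
\begin{equation}
\label{eqn:lower}
\int_M\log(\tau a)\,d\nu_t\geq-C\qquad\text{for all }t\in[t_0,0).
\end{equation}
Let $K_s=\Psi_s(\Om_2)$. By \eqref{eqn:tail} and \eqref{eqn:pushforward}, $\nu_t(K_s)=1-e^{-1}$. Since $a$ vanishes for $\bar g$, \eqref{eqn:FL} shows that $\sup_{K_s}\tau a\to0$ as $s\to\infty$. Outside $K_s$ we use $\log(\tau a)\leq\tau a\leq\tau R/3$, together with $R\geq0$ and \eqref{eqn:average-R}. We obtain
$$
\int_M\log(\tau a)\,d\nu_t\leq(1-e^{-1})\log\Big(\sup_{K_s}\tau a\Big)+\frac23\longrightarrow-\infty ,
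$$
which contradicts \eqref{eqn:lower}.
\end{proof}

Taking $t_0=-T$ in Claim~\ref{claim:never-PIC} proves (i). For (ii), note that $R\geq0$. If $R$ vanished somewhere at a time $t>-T$, the strong maximum principle would make the flow Ricci-flat, hence static and nonsingular. So $R>0$ on $M\times(-T,0)$. By Claim~\ref{claim:never-PIC}, $a$ has a zero at every time, and Lemma~\ref{lem:strong-max} completes the proof.
\end{proof}

We next use the known classifications of shrinkers to identify the remaining tangent flows which fail to be half-PIC.

\begin{proof}[Proof of Theorem~\ref{thm:models}]
By \cite{Bam20}, $N$ is a complete shrinker with at most isolated orbifold singularities. Its regular part is a smooth limit of rescalings of $(M,g(t))$, so it inherits an orientation for which it is half-NIC.

\smallskip
\noindent\textbf{Part (i).} If $N=N'\times\R$, then $N$ has no isolated singularities, so $N'$ is a smooth complete nonflat three-dimensional shrinker. By \cite{CCZ08}, $N'$ is a finite quotient of $\sph^3$ or of $\sph^2\times\R$. In the second case $N$ is a bubble-sheet, contrary to Theorem~\ref{thm:main}.

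\smallskip
\noindent\textbf{Part (ii).} Suppose that $N$ is smooth but not half-PIC. A complete nonflat shrinker has $R>0$ \cite{Che09} and finite fundamental group \cite{Wyl08}. Applying Lemma~\ref{lem:strong-max} to the self-similar flow of $N$, we see that the universal cover $\widetilde N$ is a K\"ahler shrinker with self-dual K\"ahler form. Every complete nonflat K\"ahler shrinker of complex dimension two is compact, or is $\sph^2\times\R^2$, the FIK shrinker or the BCCD shrinker \cite{CDS24,BCCD24,LW23}. Theorem~\ref{thm:main} excludes $\sph^2\times\R^2$.

If $\widetilde N$ is compact, then $N$ is diffeomorphic to $M$ as an oriented manifold. So $\widetilde N$ carries a half-PIC metric. The curvature term in the Weitzenb\"ock formula on $\Lambda^+$ is $\tr A-A$, which is positive for that metric. Hence $b^+(\widetilde N)=0$, which is impossible for a compact K\"ahler surface. This leaves the FIK and BCCD shrinkers.

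Both of these contain an embedded sphere of self-intersection $-1$, and no neighborhood of such a sphere is spin. A precompact neighborhood of this sphere immerses into $M$. So $M$ is not spin in these cases.

\smallskip
\noindent\textbf{Part (iii).} The quantity $\Theta$ is scale-invariant and nondecreasing along the flow \cite{Per02}. Any test function for Perelman's entropy with compact support in the regular part of $N$ can be transplanted to rescalings of $(M,g(t))$. If $N$ had an orbifold point with group $G$, then Gaussians concentrating at that point, cut off near the vertex, would give $\Theta(g(-T))\leq1/|G|\leq1/2$. So $N$ is smooth. Cutting off the soliton measure of $N$ shows in the same way that the Gaussian density of $N$ is at least $\Theta(g(-T))>0.57$. The density of $\widetilde N$ is $|\pi_1(N)|$ times that of $N$ and is at most $1$. Thus $N$ is simply connected.

By (ii), it remains to exclude the BCCD shrinker. The density of a toric K\"ahler shrinker of complex dimension two equals $e^{-2}\min_\xi\int_\Pi e^{-\xi\cdot y}\,dy$, where $\Pi$ is its anticanonical moment polyhedron; see \cite{CHI04,CDS24,Cif22}. For the BCCD shrinker,
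$$
\Pi=\{y_1\geq-1,\ |y_2|\leq1,\ y_1+y_2\geq-1\}.
$$
For $\xi=(2\kappa,\kappa)$ the integral equals $e^\kappa(e^\kappa-1)/\kappa^2$. Taking $\kappa=2/3$ bounds the density by $0.563<0.57$. This completes the proof.
\end{proof}

\begin{corollary}
\label{cor:FS}
Give $\CP^2$ the orientation opposite to the complex one. For a Ricci flow starting sufficiently close in $C^2$ to the Fubini--Study metric, every nonflat tangent flow at the first singular time is the FIK shrinker or a smooth half-PIC shrinker.
\end{corollary}

\begin{proof}
With this orientation, the Fubini--Study metric $g_{FS}$ has $A=\frac R6\operatorname{id}$. So all nearby metrics are half-PIC. Moreover, $\Theta(g_{FS})=9/(2e^2)>0.6$ \cite{CHI04}.

Let $\mathcal W(g,v,\tau)$ be Perelman's functional, written in terms of functions $v$ with $\int v^2\,dV_g=1$, and let $\theta>0$ be small. Given $g$ and $v$, define $v_0$ by $v_0^2\,dV_{g_{FS}}=v^2\,dV_g$. If $g$ is sufficiently close to $g_{FS}$, then
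$$
\mathcal W(g,v,\tau)\geq\mathcal W\big(g_{FS},v_0,(1-\theta)\tau\big)-C\theta\qquad\text{for all }v\text{ and }\tau,
$$
since the zeroth-order errors proportional to $\tau$ are absorbed by the positive scalar curvature term. Hence $\Theta(g)>0.57$ for $g$ near $g_{FS}$, and Theorem~\ref{thm:models}(iii) applies.
\end{proof}

\end{document}
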